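\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\tp}{^{\mathsf T}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\inter}{int}

\title{A $(2/\pi)^n$ bound for two problems of asymmetry\\ on convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Saroglou proved that two extremal problems for convex bodies of given volume have the same solutions: minimizing the volume of the largest centrally symmetric subset, and maximizing the volume of the Blaschke body. We improve the known bounds for both problems. If $K\subset\R^n$ has centroid $0$, then $|K\cap -K|\ge(2/\pi)^n|K|$. Consequently, the Blaschke body of $K$ has volume at most $(\pi/2)^{n/(n-1)}|K|$. We also prove $|K\cap-\lambda K|\ge\exp(-ne^{-\lambda/2})|K|$ for $\lambda\ge1$, and we extend Saroglou's equivalence from extremal bodies to all convex bodies.
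\end{abstract}

\section{Introduction}

Let $K\subset\R^n$, $n\ge2$, be a convex body, with volume $|K|$ and surface area measure $S_K$. Its \emph{symmetric kernel} is the centrally symmetric convex body of largest volume contained in $K$ \cite{FR}. Its \emph{Blaschke body} $\nabla K$ is the origin-symmetric body with $S_{\nabla K}=\frac12(S_K+S_{-K})$. Put
\[
m(K)=\max_{x}\frac{|K\cap(x-K)|}{|K|},\qquad b(K)=\frac{|\nabla K|}{|K|},\qquad
m_n=\min_K m(K),\qquad M_n=\max_K b(K).
\]
The quantity $m(K)$ is the K\"ovner--Besicovitch measure of symmetry. Extending \cite{BBMP}, Saroglou \cite{Sa} proved that $m(K)=m_n$ if and only if $b(K)=M_n$, that the symmetric kernel of such a body is homothetic to $\nabla K$, and that $M_n=m_n^{-1/(n-1)}$. The conjectured extremal body is the simplex $\Delta_n$, for which $m(\Delta_n)^{1/n}\to2/e=0.7357\ldots$ and $b(\Delta_n)\to e/2$.

\subsection*{Previous bounds}

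Stein \cite{St} proved $m_n\ge2^{-n}$, and Milman and Pajor \cite{MP} proved $|K\cap-K|\ge2^{-n}|K|$ when $K$ has centroid $0$. Huang, Slomka, Tkocz and Vritsiou \cite{HSTV} gained a factor $e^{c\sqrt n}$ in both estimates. Campos, van Hintum, Morris and Tiba \cite{CHMT} proved
\[
m(K)\ge 2^{-n}\exp\big(2^{-15}n/L_K^2\big),
\]
where $L_K$ is the isotropic constant, together with a similar bound at the centroid. Klartag and Lehec \cite{KL} proved that $L_K$ is bounded. Hence
\[
m_n\ge(\tfrac12+c)^n\qquad\text{and}\qquad \limsup_{n\to\infty} M_n\le 2-c
\]
for a small absolute constant $c>0$. To my knowledge these are the best previous general bounds.

The sharp bound on $L_K$, asymptotic to $1/e$, was recently announced in \cite{OAI}. Inserted in the estimate of \cite{CHMT}, it gives an exponential base below $0.5002$. The constants in \cite{CHMT} were not optimized, but running that argument with the sharp bound and the Gaussian maximum entropy inequality still gives only $\frac12(2e/\pi)^{1/6}<0.55$.

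\subsection*{New results}

We obtain the base $2/\pi=0.6366\ldots$ in every dimension.

\begin{theorem}\label{main}
Let $K\subset\R^n$ be a convex body with centroid $0$. Then
\[
|K\cap -K|\ge\Big(\frac2\pi\Big)^n|K|.
\]
More generally,
\begin{align}
|tK\cap-(1-t)K|&\ge\Big(\frac{\sin\pi t}{\pi}\Big)^n|K| &&(0<t<1),\label{sine}\\
|K\cap-\lambda K|&\ge\Big(\frac2\pi\Big)^{n\,e^{(1-\lambda)/2}}|K|\ \ge\ \exp\big(-ne^{-\lambda/2}\big)|K| &&(\lambda\ge1).\label{tail}
\end{align}
\end{theorem}

By \eqref{tail}, all but a fraction $\varepsilon\le1$ of $K$ lies in $-2\log(n/\varepsilon)K$. For fixed $\varepsilon<1$ this is asymptotically optimal up to the factor $2$. Indeed, $\Delta_n\cap-\lambda\Delta_n$ consists of the points of $\Delta_n$ whose barycentric coordinates are at most $(1+\lambda)/(n+1)$, and the largest coordinate of a random point is asymptotic to $(\log n)/n$. The order $\log n$, without the explicit constant, is also accessible through the gauge comparison inequalities of Bizeul \cite{Bi}.

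The second result is a form of Saroglou's theorem that applies to every body. Write $h_K$ for the support function, and put
\[
V_1(L,K)=\frac1n\int h_K\,dS_L,\qquad D(L,K)=\frac{V_1(L,K)^n}{|L|^{n-1}|K|}.
\]
Minkowski's inequality says that $D(L,K)\ge1$, with equality exactly when $L$ and $K$ are homothetic.

\begin{theorem}\label{duality}
Let $K$ be a convex body, translated so that its symmetric kernel is $B=K\cap-K$. There is a convex body $L$ with $\nabla L=B$ such that
\begin{equation}\label{dual}
b(K)^{n-1}\,D(\nabla K,B)\ \le\ \frac1{m(K)}\ =\ \frac{b(L)^{n-1}}{D(L,K)}.
\end{equation}
\end{theorem}

The inequality in \eqref{dual} comes from the argument of \cite{BBMP,Sa}; the new part is the identity. Together they give $M_n^{n-1}=1/m_n$, and then, for every $\varepsilon\ge0$:
\begin{itemize}
\item if $m(K)\le(1+\varepsilon)m_n$, then $D(L,K)\le1+\varepsilon$ and $(1+\varepsilon)b(L)^{n-1}\ge M_n^{n-1}$;
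\item if $(1+\varepsilon)b(K)^{n-1}\ge M_n^{n-1}$, then $m(K)\le(1+\varepsilon)m_n$ and $D(\nabla K,B)\le1+\varepsilon$.
\end{itemize}
The case $\varepsilon=0$ is Saroglou's result. Combining the two theorems gives the following.

\begin{corollary}
For every $n\ge2$, we have $m_n\ge(2/\pi)^n$ and $M_n\le(\pi/2)^{n/(n-1)}$.
\end{corollary}

Thus every limit point of $M_n$ lies between $e/2=1.359\ldots$ and $\pi/2=1.570\ldots$. Already for $n=3$, the bound $8/\pi^3>0.258$ exceeds the classical bound $m_3\ge2/9$ \cite{BR}. We do not prove the simplex conjecture.

\subsection*{Method}

We reformulate Theorem \ref{main} for cones and consider a nearly worst counterexample in a suitable high dimension. A differential inequality, obtained from two copies of the problem, forces a certain variance to be large (Section \ref{sec:diff}). Comparison with a generic hyperplane section forces the same variance to be small (Sections \ref{sec:sections} and \ref{sec:comparison}). The number $\pi$ comes from the solution $g(t)=\log(\sin(\pi t)/\pi)$ of $-g''=e^{-2g}$. The only deep input is Klartag's qualitative thin-shell theorem \cite{K1}. No bound on isotropic constants is used.

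The use of cones and of second-order conditions at an extremizer is in the spirit of \cite{K2}. Passing to two copies in order to obtain symmetric fibres is a known device, going back to Ball and used for example in \cite{NT}.

\section{Reformulation for cones}

A \emph{cone} will mean a pointed polyhedral convex cone $C$ with nonempty interior in a Euclidean space of dimension $N$. For $s\in\inter C$, let $[0,s]=C\cap(s-C)$. For $0<t<1$, define
\begin{align*}
\Lambda(y)&=\log\int_Ce^{-y\cdot x}dx, & H(s)&=\inf_y\{y\cdot s+\Lambda(y)\},\\
W(s,y)&=\log\int_{[0,s]}e^{-y\cdot z}dz, & G(s,t)&=\inf_y\{t\,y\cdot s+W(s,y)\}.
\end{align*}
We add the subscript $C$ when needed. The function $-H$ is the entropic barrier \cite{BE}.

We use some standard facts about exponential families. Since $s\in\inter C$ and $ts\in\inter[0,s]$, each infimum is attained at a unique point. Let $X$ and $Z$ be random vectors in $C$ and $[0,s]$, with densities proportional to $e^{-y\cdot x}$ for the respective minimizers $y$. Then $\E X=s$ and $\E Z=ts$. The function $H$ is smooth, $H(s)$ is the entropy $h(X)$, and
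\begin{equation}\label{hessH}
-\nabla^2H(s)=\Cov(X)^{-1}.
\end{equation}
The difference $G-H$ is invariant under invertible linear maps of $(C,s)$. For fixed $t$, it is additive under Cartesian products. Set
\[
g_*(t)=\inf_{N,\,C,\,s}\frac{G_C(s,t)-H_C(s)}{N}.
\]

\begin{lemma}\label{bodies}
If $K\subset\R^n$ has centroid $0$, then $|tK\cap-(1-t)K|\ge e^{ng_*(t)}|K|$.
\end{lemma}

\begin{proof}
By approximation we may assume that $K$ is a polytope. Take $N=kn+1$, $C=\{(rx,r):x\in K^k,\ r\ge0\}$ and $s=(0,1)$. The density proportional to $e^{-Nr}$ on $C$ has mean $s$. Hence
\[
H(s)=N+\log\frac{(N-1)!\,|K|^k}{N^N}=k\log|K|+O(\log N).
\]
The function $\phi(r)=\log|rK\cap-(1-r)K|$ is concave on $(0,1)$ by the Brunn--Minkowski inequality. Let $p$ be a supergradient of $\phi$ at $t$. The choice $y=(0,kp)$ gives
\[
G(s,t)\le kpt+\log\int_0^1e^{k(\phi(r)-pr)}dr\le k\phi(t).
\]
Divide $G-H\ge Ng_*(t)$ by $k$ and let $k\to\infty$.
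\end{proof}

The next lemma is the Milman--Pajor bound in this setting, with the usual entropy proof (compare \cite{HSTV}). It will supply boundary conditions.

\begin{lemma}\label{crude}
$g_*(t)\ge\log(t(1-t))$.
\end{lemma}

\begin{proof}
A random vector $Y$ with values in a set $A$ satisfies $h(Y)\le y\cdot\E Y+\log\int_Ae^{-y\cdot x}dx$ for every $y$. Let $X'$ be an independent copy of $X$, and let $S=tX+(1-t)X'$. Then $h(S)\le H(s)$, so
\[
h(tX\mid S)=h(tX)+h((1-t)X')-h(S)\ge H(s)+N\log(t(1-t)).
\]
On the other hand $tX\in[0,S]$, and $W(\cdot,y)$ is concave by Pr\'ekopa's theorem. Thus, for every $y$,
\[
h(tX\mid S)\le t\,y\cdot s+\E W(S,y)\le t\,y\cdot s+W(s,y).\qedhere
\]
\end{proof}

\section{A differential inequality}\label{sec:diff}

In this section $N\ge3$. Let $u_i$ be the inner unit facet normals of $C$. Then
\[
[0,s]=\{z:0\le u_i\cdot z\le u_i\cdot s\text{ for all }i\},
\]
and we put $F_i=\{z\in[0,s]:u_i\cdot z=u_i\cdot s\}$.

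\begin{lemma}\label{smooth}
The functions $W$ and $G$ are $C^2$. For smooth $\phi$,
\begin{equation}\label{firstvar}
\nabla_s\int_{[0,s]}\phi=\sum_iu_i\int_{F_i}\phi .
\end{equation}
\end{lemma}

\begin{proof}
Consider bounded polyhedra $Q(p)=\{z:v_j\cdot z\le p_j\text{ for all }j\}$ with fixed $v_j\ne0$. On the open set of $p$ for which the bounding hyperplanes are pairwise distinct, $\int_{Q(p)}\phi$ is $C^1$, with $j$th partial derivative $|v_j|^{-1}\int_{Q(p)\cap\{v_j\cdot z=p_j\}}\phi$. This follows from Fubini's theorem, since these section integrals are continuous by dominated convergence. The integrand may also depend smoothly on parameters. This proves \eqref{firstvar} and shows that $\nabla_ye^W$ is $C^1$.

The $u_i$ generate distinct extreme rays of the pointed dual cone, so any three of them are linearly independent. Hence the polytope
\[
F_i-s=\{z\in u_i^\perp:-u_j\cdot s\le u_j\cdot z\le0\text{ for all }j\ne i\}
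\]
has pairwise distinct bounding hyperplanes in $u_i^\perp$. The same fact now shows that $\nabla_se^W$ is $C^1$. Thus $W$ is $C^2$.

Since $\nabla_y^2W$ is positive definite, the minimizer $y(s,t)$ defining $G$ is $C^1$ by the implicit function theorem. Therefore $\nabla_sG=\nabla_sW+ty$ and $G_t=y\cdot s$ are $C^1$.
\end{proof}

\begin{proposition}\label{key}
Let $\Sigma=\Cov(Z)$ and $\Gamma=-\nabla_s^2G(s,t)$, and let $P$ be the orthogonal projection onto $s^\perp$. Then $G_{tt}<0$, and for every $c\in\R$,
\[
\frac{(N+cG_t)^2}{-G_{tt}}\le\frac N{N-1}\tr(\Sigma P\Gamma P)+2c\big((2t-1)N+t(1-t)G_t\big)+c^2N.
\]
\end{proposition}

\begin{proof}
We write $A[v]=v\cdot Av$ for a matrix $A$, and identify scalars with scalar matrices.

\medskip\noindent\emph{Step 1: identities.} As functions of the independent variables $(s,y)$, put
\[
q=\nabla_sW,\qquad \mu=-\nabla_yW,\qquad R=-\nabla_s^2W,\qquad \Sigma=\nabla_y^2W,\qquad M=(\partial\mu_i/\partial s_j)_{i,j}.
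\]
Scaling gives $W(rs,y/r)=W(s,y)+N\log r$, so $q\cdot s+y\cdot\mu=N$. Differentiating this in $y$ and in $s$ gives
\[
Ms=\mu-\Sigma y,\qquad Rs=q+M\tp y.
\]
By \eqref{firstvar},
\begin{equation}\label{boundary}
\sum_iu_i\int_{F_i}e^{-y\cdot z}=e^Wq,\qquad
\sum_i\int_{F_i}z\,u_i\tp e^{-y\cdot z}=e^W(M+\mu q\tp).
\end{equation}
Take the trace of the second formula and use $u_i\cdot z=u_i\cdot s$ on $F_i$. This gives $\tr M=q\cdot(s-\mu)$. Consequently
\begin{equation}\label{ident}
R[s]=N-\Sigma[y],\qquad q\cdot(Ms-s)=-\tr M-q\cdot\Sigma y.
\end{equation}
From now on everything is evaluated at $y=y(s,t)$. Thus $\mu=ts$ and $\Sigma=\Cov(Z)$.

\medskip\noindent\emph{Step 2: two copies.} Keep $s,y,c$ fixed. For small $\alpha,\beta$, define
\[
I(\alpha,\beta)=\int_C\int_C e^{-y\cdot(x+x')}\,
\one_C\big(s+\alpha(x+cs)-x'\big)\,\one_C\big(s+\beta(x'+cs)-x\big)\,dx\,dx'.
\]
The integrands are supported in a fixed bounded set, as one sees by applying a linear functional that is positive on $C\setminus\{0\}$. Also $I(0,0)=e^{2W}$. We claim that
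\begin{equation}\label{twocopies}
I(\alpha,\beta)\le I(0,0)\qquad\text{for}\quad\alpha=\frac\varepsilon{1-\varepsilon},\quad\beta=-\frac\varepsilon{1+\varepsilon}.
\end{equation}
Write $x=a+v$, $x'=a-v$ and $d(a)=2a-(1-c)s$. After multiplication by $1-\varepsilon$ and $1+\varepsilon$ respectively, the arguments of the two indicators become $(s-a)\pm(v+\varepsilon d(a))$. With $\Omega(a)=\{v:a+v\in C,\ a-v\in C\}$, we get
\[
I(\alpha,\beta)=2^N\int e^{-2y\cdot a}\,\big|\Omega(a)\cap\big(\Omega(s-a)-\varepsilon d(a)\big)\big|\,da.
\]
Both sets $\Omega$ are convex and origin-symmetric. The volume in the integrand is therefore an even log-concave function of $\varepsilon$, and it is largest at $\varepsilon=0$. This proves \eqref{twocopies}.

\medskip\noindent\emph{Step 3: expansion.} Put $\tau=t+c$, so that $\E(Z+cs)=\tau s$. By Lemma \ref{smooth} and Taylor's formula,
\begin{align}
e^{-2W}I(\alpha,0)&=\E\, e^{W(s+\alpha(Z+cs),y)-W(s,y)}\notag\\
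&=1+\alpha\tau\,q\cdot s+\frac{\alpha^2}2\Big(\Sigma[q]+\tau^2(q\cdot s)^2-\tr(R\Sigma)-\tau^2R[s]\Big)+o(\alpha^2),\label{pure}
\end{align}
and $I(0,\beta)=I(\beta,0)$.

The mixed difference $I(\alpha,\beta)-I(\alpha,0)-I(0,\beta)+I(0,0)$ is the integral over $C\times C$ of
\[
e^{-y\cdot(x+x')}\big[\one_C(s+\alpha(x+cs)-x')-\one_C(s-x')\big]\big[\one_C(s+\beta(x'+cs)-x)-\one_C(s-x)\big].
\]
This vanishes unless each of $x,x'$ satisfies the inequalities defining $[0,s]$ up to $O(\varepsilon)$ and lies within $O(\varepsilon)$ of the hyperplane of some $F_i$. The pairs for which one of the two points is also within $O(\varepsilon)$ of a second bounding hyperplane of $[0,s]$ have measure $O(\varepsilon^3)$. For the remaining pairs, write $x=z+ru_i$ and $x'=z'+r'u_j$, with $z\in F_i$, $z'\in F_j$ and $r,r'=O(\varepsilon)$. The two brackets are then
\[
\one\{r'\le\alpha\,u_j\cdot(x+cs)\}-\one\{r'\le0\},\qquad
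\one\{r\le\beta\,u_i\cdot(x'+cs)\}-\one\{r\le0\}.
\]
Replacing $x,x'$ by $z,z'$ moves the thresholds by $O(\varepsilon^2)$ and changes the exponential by $O(\varepsilon)$, so it changes the integral by $O(\varepsilon^3)$. Now integrate in $r,r'$. Up to $O(\varepsilon^3)$, the mixed difference equals
\begin{equation}\label{mixed}
\alpha\beta\sum_{i,j}\int_{F_i}\int_{F_j}\big(u_j\cdot(z+cs)\big)\big(u_i\cdot(z'+cs)\big)e^{-y\cdot(z+z')}
=\alpha\beta\,e^{2W}\tr\big((M+\tau sq\tp)^2\big),
\end{equation}
where we used \eqref{boundary}.

Up to $O(\varepsilon^3)$ we have $\alpha+\beta=2\varepsilon^2$ and $\alpha^2=\beta^2=-\alpha\beta=\varepsilon^2$. Insert \eqref{pure} and \eqref{mixed} in \eqref{twocopies}. The terms $\tau^2(q\cdot s)^2$ cancel, and the coefficient of $\varepsilon^2$ gives
\[
\Sigma[q]\le\tr(R\Sigma)+\tr(M^2)+\tau^2R[s]+2\tau\,q\cdot(Ms-s).
\]
By \eqref{ident}, this is
\begin{equation}\label{core}
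\Sigma[q+\tau y]\le\tr(R\Sigma)+\tr\big((M-\tau)^2\big).
\end{equation}

\medskip\noindent\emph{Step 4: passage to $G$.} Put $\xi=\nabla_sG=q+ty$. Differentiating $\mu(s,y(s,t))=ts$ gives $D_sy=\Sigma^{-1}(M-t)$ and $\partial_ty=-\Sigma^{-1}s$. Hence
\[
G_t=y\cdot s,\qquad -G_{tt}=\Sigma^{-1}[s]>0,\qquad \Gamma=R+(M-t)\tp\Sigma^{-1}(M-t).
\]
Apply $\tr(A^2)\le\tr(A\tp A)$ to $A=\Sigma^{-1/2}(M-t)\Sigma^{1/2}$. It gives
\[
\tr(R\Sigma)+\tr\big((M-t)^2\big)\le\tr(\Sigma\Gamma).
\]
Step 1 also gives $\xi\cdot s=N$ and $\tr M=(1-t)(N-tG_t)$. So \eqref{core} implies
\begin{equation}\label{core2}
\Sigma[\xi+cy]\le\tr(\Sigma\Gamma)+2c\big((2t-1)N+t(1-t)G_t\big)+c^2N.
\end{equation}
By the Cauchy--Schwarz inequality, the left side is at least
\[
\frac{((\xi+cy)\cdot s)^2}{\Sigma^{-1}[s]}=\frac{(N+cG_t)^2}{-G_{tt}}.
\]
Finally, differentiating $\xi\cdot s=N$ in $s$ gives $\Gamma s=\xi$. The symmetric matrix $\Gamma_0=\Gamma-\xi\xi\tp/N$ therefore annihilates $s$, so $\Gamma_0=P\Gamma_0P\preceq P\Gamma P$. Using \eqref{core2} with $c=0$,
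\[
\tr(\Sigma\Gamma)=\tr(\Sigma\Gamma_0)+\frac1N\Sigma[\xi]\le\tr(\Sigma P\Gamma P)+\frac1N\tr(\Sigma\Gamma).
\]
Thus $\tr(\Sigma\Gamma)\le\frac N{N-1}\tr(\Sigma P\Gamma P)$, which completes the proof.
\end{proof}

\section{Generic hyperplane sections}\label{sec:sections}

A random vector is \emph{isotropic} if it has mean $0$ and identity covariance. Linear images and independent sums of log-concave random vectors are log-concave, and we always use log-concave versions of densities. We need the following known facts. For (F1) and (F2), see \cite{BGVV} and \cite[Proposition 2]{CS}.

\begin{itemize}
\item[(F1)] (Borell's lemma.) If $Y$ is log-concave and $\|\cdot\|$ is a seminorm, then $\E\|Y\|^4\le C_0(\E\|Y\|^2)^2$, with $C_0$ absolute.
\item[(F2)] In a fixed dimension, every sequence of isotropic log-concave densities has a subsequence converging weakly, and with all moments, to an isotropic log-concave density $\varphi$. The convergence is pointwise on the interior of the support of $\varphi$. This interior contains $0$, and $\varphi$ is bounded and decays exponentially. In dimension one, an isotropic log-concave density is at most $1$.
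\item[(F3)] (Thin shell: \cite[Theorem 1.4]{K1}, combined with (F1).) There is a sequence $\varepsilon_k\to0$ such that $\E\big||Y|^2-k\big|\le k\varepsilon_k$ for every isotropic log-concave $Y$ in $\R^k$.
\end{itemize}

Write $f_Y$ for the density of $Y$. For a unit vector $\ell$, put
\[
\Theta_Y(\ell)=\inf_{w\in\ell^\perp}\int_{\ell^\perp}e^{w\cdot x}f_Y(x)\,dx .
\]
The infimum over $w$ accounts for the fact that a section of a centered density need not be centered. Part (ii) below combines the normality of typical marginals \cite{DF} with the near-linearity of typical conditional means \cite{HL}. We prove the form that we need.

\begin{lemma}\label{sections}
{\rm(i)} There is an absolute $c_0>0$ such that $\Theta_X(\ell)\ge c_0$ for every isotropic log-concave $X$ in $\R^N$, $N\ge2$, and every unit vector $\ell$.

{\rm(ii)} For a sequence of dimensions $N\to\infty$, let $X_N$ and $Z_N$ be log-concave in $\R^N$, with $X_N$ isotropic and $\E Z_N=0$. Let $P_N$ be the orthogonal projection onto a linear hyperplane $E_N$. Suppose that $\Var(\ell\cdot Z_N)$ is bounded uniformly in $N$ and in unit vectors $\ell\in E_N$, and that
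\[
\frac{\E|P_NZ_N|^2}{N-1}\to\sigma^2,\qquad\sigma>0.
\]
Then there are unit vectors $\ell_N\in E_N$ with
\[
f_{\ell_N\cdot Z_N}(0)\to\frac1{\sigma\sqrt{2\pi}},\qquad \liminf\Theta_{X_N}(\ell_N)\ge\frac1{\sqrt{2\pi}}.
\]
\end{lemma}

\begin{proof}
(i) Write $w=rv$, with $r\ge0$ and $v\perp\ell$ a unit vector. Let $\varphi$ be the isotropic log-concave density of $(\ell\cdot X,v\cdot X)$. Then
\begin{equation}\label{plane}
\int_{\ell^\perp}e^{w\cdot x}f_X(x)\,dx=\int_\R e^{rp}\varphi(0,p)\,dp.
\end{equation}
This is at least $\int_0^\infty\varphi(0,p)\,dp$, which is bounded away from $0$ by (F2) and Fatou's lemma.

(ii) Drop the index $N$, put $d=N-1$, and let primes denote independent copies. Diagonalizing the covariance of $PZ$, write
\[
|PZ|^2=\sum_{i=1}^d\lambda_iY_i^2=\sum_{k=1}^d(\lambda_k-\lambda_{k+1})\sum_{i\le k}Y_i^2,
\]
where $Y$ is isotropic and log-concave, and $\lambda_1\ge\dots\ge\lambda_d>\lambda_{d+1}=0$. By (F3),
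\[
\E\big||PZ|^2-\E|PZ|^2\big|\le\lambda_1\max_{k\le d}k\varepsilon_k=o(d).
\]
The same argument applies to $Z-Z'$ and to $X$. Thus, in $L^1$,
\begin{equation}\label{shell}
|PZ|^2/d\to\sigma^2,\qquad |P(Z-Z')|^2/d\to2\sigma^2,\qquad |PX|^2/d\to1.
\end{equation}

Let $\gamma$ be an independent centered Gaussian vector with covariance $P/d$. Then $\E|\gamma|^2=1$ and $|\gamma|\to1$ in probability. Fix $\omega\in\R$, and put
\[
\psi(\gamma)=\E_Z\,e^{i\omega\gamma\cdot Z},\qquad\Psi(\gamma)=\E_X\big[Xe^{i\omega\gamma\cdot X}\big],\qquad\kappa=e^{-\omega^2/2}.
\]
We claim that, in $L^2$ with respect to $\gamma$,
\begin{equation}\label{fourier}
\psi(\gamma)\to e^{-\omega^2\sigma^2/2},\qquad|\Psi(\gamma)-i\omega\kappa\gamma|\to0.
\end{equation}
The first limit follows from \eqref{shell}, because
\[
\E\psi=\E e^{-\omega^2|PZ|^2/(2d)},\qquad \E|\psi|^2=\E e^{-\omega^2|P(Z-Z')|^2/(2d)}.
\]
For the second, put $a=e^{-\omega^2|PX|^2/(2d)}$, define $a'$ in the same way from $X'$, and put $\zeta=\omega^2\,PX\cdot PX'/d$. By \eqref{shell}, $a\to\kappa$ in $L^2$. Integrating first in $\gamma$,
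\[
\E[\gamma\cdot\Psi]=i\omega\,\E\big[a|PX|^2/d\big]\to i\omega\kappa,\qquad \E|\Psi|^2=\E\big[(X\cdot X')\,aa'e^\zeta\big].
\]
By (F1), $\|X\cdot X'\|_4=O(N^{1/2})$ and $\|\zeta\|_4=O(N^{-1/2})$. Split $e^\zeta$ into the three terms $1$, $\zeta$ and $e^\zeta-1-\zeta$.
\begin{itemize}
\item The first contributes $|\E[aX]|^2\le\Var(a)\to0$, by Bessel's inequality.
\item The variable $(X\cdot X')\zeta$ has mean $\omega^2$ and is bounded in $L^2$, while $aa'\to\kappa^2$ in $L^2$. So the second contribution tends to $\omega^2\kappa^2$.
\item Since $aa'\le1$ and $aa'e^\zeta\le1$, we have $aa'|e^\zeta-1-\zeta|\le\zeta^2/2$. So the third contribution is $O(N^{-1/2})$.
\end{itemize}
Hence $\E|\Psi|^2\to\omega^2\kappa^2$, and expanding the square proves \eqref{fourier}.

By a diagonal argument, choose deterministic $\gamma_N\in E_N\setminus\{0\}$ with $|\gamma_N|\to1$ such that \eqref{fourier} holds along $\gamma_N$ for every rational $\omega$. Put $\ell_N=\gamma_N/|\gamma_N|$. The variables $\ell_N\cdot Z_N$ have bounded variances, so \eqref{fourier} shows that they converge in law to a centered Gaussian of variance $\sigma^2$. By (F1) their variances converge, and by (F2) so do their densities at $0$.

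It remains to bound \eqref{plane} from below for arbitrary unit vectors $v_N\perp\ell_N$ and numbers $r_N\ge0$. Passing to a subsequence, we may assume that $r_N\to r\in[0,\infty]$ and that $(\ell_N\cdot X_N,v_N\cdot X_N)$ converges as in (F2) to a pair $(U,V)$ with density $\varphi$. By \eqref{fourier},
\[
\E[Ue^{i\omega U}]=i\omega e^{-\omega^2/2},\qquad\E[Ve^{i\omega U}]=0
\]
for rational, and hence all, $\omega$. So $U$ is standard Gaussian and $\E[V\mid U]=0$.

The line $\{0\}\times\R$ meets the boundary of the support of $\varphi$ in at most two points. By dominated convergence, $\int\varphi(u,p)\,dp$ and $\int p\,\varphi(u,p)\,dp$ are therefore continuous at $u=0$. It follows that
\[
\int\varphi(0,p)\,dp=\frac1{\sqrt{2\pi}},\qquad\int p\,\varphi(0,p)\,dp=0.
\]
If $r<\infty$, Fatou's lemma and $e^{rp}\ge1+rp$ show that the lower limit of \eqref{plane} is at least $1/\sqrt{2\pi}$. If $r=\infty$, Fatou's lemma shows that it is infinite.
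\end{proof}

\section{A comparison principle and the proof of Theorem \ref{main}}\label{sec:comparison}

\begin{proposition}\label{comparison}
Let $g$ be a $C^2$ function with $g''<0$ on an open interval $\mathcal I\subseteq(0,1)$, with $\limsup(g-g_*)\le0$ at both ends of $\mathcal I$. Suppose that for each $t\in\mathcal I$ there is $c\in\R$ such that
\begin{equation}\label{sub}
e^{2g}+2c\big(2t-1+t(1-t)g'\big)+c^2\le\frac{(1+cg')^2}{-g''}.
\end{equation}
Then $g\le g_*$ on $\mathcal I$.
\end{proposition}

\begin{proof}
Suppose that $g>g_*$ at some point. After subtracting a small positive constant from $g$, this is still true, inequality \eqref{sub} is strict, and $g\le g_*$ outside a compact interval $\mathcal I_0\subset\mathcal I$.

\medskip\noindent\emph{Step 1: choice of the dimension.} Put
\[
J_C(s,t)=G_C(s,t)-H_C(s)-Ng(t).
\]
Let $a_N$ be the infimum of $J_C(s,t)$ over all $N$-dimensional cones $C$, all $s\in\inter C$ and all $t\in\mathcal I$. We have $J_C\ge0$ for $t\notin\mathcal I_0$, so each $a_N$ is finite by Lemma \ref{crude}. Some value of $J$ is negative, and Cartesian powers then show that $(a_N)$ is unbounded below. Hence there are infinitely many $N\ge3$ with
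\begin{equation}\label{record}
a_N\le a_{N-1},\qquad a_N<-1.
\end{equation}
We consider only these $N$.

\medskip\noindent\emph{Step 2: a near-minimizer.} Choose $C,s_0,t_0$ with $J_C(s_0,t_0)\le a_N+1/N<0$. Let $y_0$ be the minimizer defining $H(s_0)$, and put
\[
\Pi(s)=y_0\cdot s+\Lambda(y_0)-H(s).
\]
Then $\Pi\ge0$ and $\Pi(s_0)=0$.

The sublevel sets of $\Pi$ are compact subsets of $\inter C$. They are bounded because $H(s)\le\frac12y_0\cdot s+\Lambda(y_0/2)$ and $y_0$ is positive on $C\setminus\{0\}$. Moreover, if $s\to\bar s$ with $u_i\cdot\bar s=0$, then
\[
\limsup H(s)\le y_0\cdot\bar s+\Lambda(y_0+ru_i)
\]
for every $r>0$, and the right side tends to $-\infty$ as $r\to\infty$.

It follows that $J_C+\Pi/N$ attains its minimum over $\inter C\times\mathcal I$ at some $(s,t)$ with $t\in\mathcal I_0$, and that
\begin{equation}\label{nearmin}
J_C(s,t)\le a_N+1/N.
\end{equation}
Let $X$ and $Z$ be the random vectors associated with $(C,s,t)$. After a linear map, we may assume that $\Cov(X)=\mathrm{Id}$. By \eqref{hessH}, the first- and second-order conditions at the minimum give
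\[
G_t=Ng'(t),\qquad -G_{tt}\le-Ng''(t),\qquad\Gamma\preceq(1+1/N)\,\mathrm{Id}.
\]
Put $\sigma_N^2=\tr(\Sigma P)/(N-1)$, with $\Sigma$ and $P$ as in Proposition \ref{key}. That proposition gives, for every $c\in\R$,
\begin{equation}\label{large}
\frac{(1+cg'(t))^2}{-g''(t)}\le\Big(1+\frac1N\Big)\sigma_N^2+2c\big(2t-1+t(1-t)g'(t)\big)+c^2 .
\end{equation}

\medskip\noindent\emph{Step 3: sections.} Let $\ell\perp s$ be a unit vector. Then $C'=C\cap\ell^\perp$ is a cone in $\ell^\perp$ with $s$ in its relative interior, and $C'\cap(s-C')=[0,s]\cap\ell^\perp$. In the definition of $G_{C'}$, test the projection of the minimizer for $G_C$. In the definition of $H_{C'}$, write the variable as the projection of the minimizer for $H_C$, minus $w$. This gives
\[
G_{C'}(s,t)\le G_C(s,t)+\log f_{\ell\cdot Z}(0),\qquad H_{C'}(s)=H_C(s)+\log\Theta_{X-s}(\ell).
\]
By \eqref{record} and \eqref{nearmin}, $J_{C'}(s,t)\ge a_{N-1}\ge J_C(s,t)-1/N$. Since $C'$ has dimension $N-1$, we conclude that
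\begin{equation}\label{small}
e^{g(t)}f_{\ell\cdot Z}(0)\ge e^{-1/N}\,\Theta_{X-s}(\ell)\qquad\text{for every unit vector }\ell\perp s.
\end{equation}
By (F2), $f_{\ell\cdot Z}(0)\le\Var(\ell\cdot Z)^{-1/2}$. Together with Lemma \ref{sections}(i), this shows that $\Var(\ell\cdot Z)$ is bounded uniformly in these $\ell$ and in $N$. In particular, $\sigma_N$ is bounded.

\medskip\noindent\emph{Step 4: contradiction.} Let $N\to\infty$ along a subsequence on which $t\to\bar t\in\mathcal I_0$ and $\sigma_N\to\sigma\ge0$. Take the number $c$ for which \eqref{sub} holds strictly at $\bar t$. Comparing with the limit of \eqref{large} gives $\sigma>e^{g(\bar t)}$.

Now apply Lemma \ref{sections}(ii) to $X-s$, $Z-ts$ and the hyperplane $s^\perp$. Along the resulting vectors $\ell_N$, inequality \eqref{small} yields
\[
\frac{e^{g(\bar t)}}{\sigma\sqrt{2\pi}}\ge\frac1{\sqrt{2\pi}}.
\]
Thus $\sigma\le e^{g(\bar t)}$, a contradiction.
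\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
First take $g(t)=\log(\sin(\pi t)/\pi)$ on $(0,1)$. Then $-g''=e^{-2g}$, so \eqref{sub} holds with $c=0$. At both ends $g(t)-\log(t(1-t))\to0$, so Lemma \ref{crude} gives the boundary conditions. Hence
\begin{equation}\label{gsine}
g_*(t)\ge\log\frac{\sin\pi t}\pi .
\end{equation}
Lemma \ref{bodies} now gives \eqref{sine}. The case $t=1/2$ is $|K\cap-K|\ge(2/\pi)^n|K|$.

Next, on $(0,1/2)$ take
\[
g(t)=\log t-\eta(t),\qquad\eta(t)=\log(\pi/2)\,e^{1-1/(2t)}.
\]
The boundary condition holds at $0$ by Lemma \ref{crude}, and at $1/2$ by \eqref{gsine}. Put $k=\eta/(2t)$. Since $ue^{1-u}\le1$ for all $u$, we have $0<k<1$. Put also
\[
A_1=1+\frac k2-\frac k{2t},\qquad A_2=1-2k+\frac k{2t}\ge1-k>0.
\]
Direct differentiation gives $g'=(1-k)/t$ and $-g''=A_2/t^2$. Choose $c=t$. Since $e^{2g}\le t^2$, the left side of \eqref{sub} is at most
\[
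t^2+2t\big(t-(1-t)k\big)+t^2=4t^2A_1.
\]
The right side equals $t^2(2-k)^2/A_2$. So \eqref{sub} follows from
\[
4A_1A_2\le(A_1+A_2)^2=\big(2-\tfrac32k\big)^2\le(2-k)^2.
\]
Thus $g\le g_*$ on $(0,1/2)$, and also at $t=1/2$ by \eqref{gsine}. Lemma \ref{bodies} with $t=1/(1+\lambda)$ gives the first inequality in \eqref{tail}. The second holds because $\sqrt e\,\log(\pi/2)<1$.
\end{proof}

\section{Proof of Theorem \ref{duality}}

For a continuous function $F$ on $S^{n-1}$, let $[F]=\{x:x\cdot u\le F(u)\text{ for all }u\in S^{n-1}\}$. As in \cite{Sa}, we use Aleksandrov's formulas \cite[Section 7.5]{Sch}. If $F>0$ and $\phi$ is continuous, then
\[
|[F]|=\frac1n\int F\,dS_{[F]},\qquad\frac d{d\varepsilon}\Big|_{\varepsilon=0}|[F+\varepsilon\phi]|=\int\phi\,dS_{[F]}.
\]
For $v\in\R^n$, put $F_v(u)=\min\{h_K(u)+v\cdot u,\ h_K(-u)-v\cdot u\}$. Then $[F_v]=(K+v)\cap-(K+v)$, whose volume is largest at $v=0$. Also $F_0>0$ and $[F_0]=B$.

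By concavity in $v$, we have $F_0+\varepsilon(F_v-F_0)\le F_{\varepsilon v}$ for $0\le\varepsilon\le1$. The derivative formula therefore gives $\int(F_v-F_0)\,dS_B\le0$. Replace $v$ by $\varepsilon v$, divide by $\varepsilon$, and let $\varepsilon\downarrow0$. With
\[
A=\{u:h_K(u)<h_K(-u)\},\qquad E=\{u:h_K(u)=h_K(-u)\},
\]
dominated convergence and the evenness of $S_B$ give
\[
2v\cdot\int_Au\,dS_B\le\int_E|v\cdot u|\,dS_B\qquad(v\in\R^n).
\]
The right side is the support function of the origin-symmetric compact convex set
\[
\Big\{\int_E\vartheta(u)\,u\,dS_B:\ \vartheta\text{ measurable},\ |\vartheta|\le1\Big\}.
\]
Hence some such $\vartheta$ satisfies $\int_E\vartheta u\,dS_B=-2\int_Au\,dS_B$. Replacing $\vartheta$ by its odd part does not change this integral. Extend $\vartheta$ by $1$ on $A$ and by $-1$ on $-A$.

The measure $(1+\vartheta)S_B$ is nonnegative, has centroid $0$, and has even part $S_B$. In particular, it is not concentrated on a great subsphere. By Minkowski's existence theorem, it equals $S_L$ for a convex body $L$, and $\nabla L=B$.

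The measure $S_L$ vanishes on $-A$, and outside $-A$ the function $h_K$ agrees with the even function $F_0$. Therefore
\[
V_1(L,K)=\frac1n\int F_0\,dS_L=\frac1n\int F_0\,dS_B=|B|.
\]
Thus $D(L,K)=|B|^n/(|L|^{n-1}|K|)=m(K)\,b(L)^{n-1}$, which is the identity in \eqref{dual}.

Finally, since $B=-B\subseteq K$, we have $V_1(\nabla K,B)=V_1(K,B)\le|K|$. Hence
\[
m(K)\,b(K)^{n-1}D(\nabla K,B)=\frac{V_1(\nabla K,B)^n}{|K|^n}\le1,
\]
which is the inequality in \eqref{dual}. \qed

\end{document}
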